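\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\mP}{\mathbb P}
\newcommand{\dif}{\mathrm d}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\tilde\rho}

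\title{Metastability and slow mixing of the 2D Navier--Stokes equations\\ with a multiplicative Gaussian noise at small viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At a fixed viscosity $\nu$, the stochastic 2D Navier--Stokes equations mix exponentially fast, even if the noise acts in only four directions. We prove that the mixing time need not be bounded by any power of the Reynolds number. For an explicit and arbitrarily small steady force, and for any bounded smooth noise whose wave vectors avoid the coordinate axes, both independent of $\nu$, the mixing time on the square torus exceeds $\exp(\nu^{-1/5})$ for all small $\nu$. For every bounded smooth noise, additive or multiplicative, degenerate or not, there are steady forces which tend to zero with $\nu$ and make the mixing time exceed $\exp(\nu^{-\theta})$. In both cases the same force sustains a horizontal jet and a vertical jet, and the fluid remembers in which of them it started. The proof combines an energy--Casimir functional with a nonlinear inviscid damping estimate. The main difficulty is to control the position of the jet, which is invisible to the energy and to the Casimirs.

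\medskip\noindent
\emph{MSC:} 60H15; 35Q30; 37A25; 76E30.\\
\emph{Keywords:} Stochastic Navier--Stokes equations; mixing time; metastability; inviscid limit.
\end{abstract}

\section{Introduction and main results}

The statistical theory of turbulence assumes that a stirred fluid forgets its initial state, so that time averages may be replaced by averages over one stationary law. For the randomly forced 2D Navier--Stokes equations this is a theorem at each fixed viscosity. Turbulence, however, concerns small viscosity, and the theorem describes an experiment only if the time needed to forget grows moderately with the Reynolds number. Very long-lived large-scale states have been seen in the laboratory \cite{So86} and in simulations \cite{BS09}. The purpose of this article is to prove that the time needed to forget can grow faster than every power of the Reynolds number, although the noise keeps a fixed strength.

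We first review what is known. Hairer and Mattingly \cite{HM06,HM08,HM11} proved unique ergodicity and exponential mixing for an additive noise acting on a few Fourier modes. Dong and Peng \cite{DP24} extended this to a degenerate multiplicative noise, and we use their form of the noise. Peng, Zhai and Zhang \cite{PZZ24} treated a degenerate jump noise, and Liu, Xiang and Zhang \cite{LXZ26} a noise localized in space. The standard model \cite{HM08,KS12} also contains a steady force; irreducibility in its presence comes from the controllability theory of Agrachev and Sarychev \cite{AS06}, see also \cite{GHM18}. Hairer and Stacy \cite{HS26} studied the loss of uniqueness at small viscosity for noises which violate the bracket condition of \cite{HM06}.

These mixing theorems do not say how the rate depends on $\nu$. The natural guess for the mixing time is the viscous time $1/\nu$, on which the energy relaxes. Bedrossian and Liss \cite{BL21} confirmed it for Galerkin truncations without a steady force. To the best of our knowledge, for a fixed non-vanishing noise satisfying the bracket condition, no lower bound beyond the viscous time scale was known.

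Let $\T^2=[-\pi,\pi]^2$, with coordinates $(x,y)$ and normalized Lebesgue measure. Let $H$ be the space of real $L^2$ functions of mean zero, with scalar product $\la\cdot,\cdot\ra$ and norm $\|\cdot\|$. Put $G=(-\Delta)^{-1}$, and let $\cK w=(\p_yGw,-\p_xGw)$ be the velocity with vorticity $w$. We consider
\begin{equation}\label{NS}
\dif w+\cK w\cdot\nabla w\,\dif t=(\nu\Delta w+h)\,\dif t+\sum_{k\in\cZ_0}q_k(w)e_k\,\dif W_k(t).
\end{equation}
Here $\cZ_0\subset\Z^2\setminus\{0\}$ is finite or infinite, and the $W_k$ are independent standard Brownian motions. We set $e_k=\sin(k_1x+k_2y)$ if the first non-zero coordinate of $k$ is positive, and $e_k=\cos(k_1x+k_2y)$ otherwise. The first of the next two conditions is always assumed.

\begin{condition}\label{C1}
Each $q_k:H\to\R$ is bounded by $\aleph_k$ and has Lipschitz constant at most $\aleph_k$, and $\sum_k|k|^6\aleph_k^2\le\aleph^2$ for some $\aleph\ge1$ independent of $\nu$.
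\end{condition}

\begin{condition}\label{C2}
Every $k\in\cZ_0$ satisfies $k_1k_2\ne0$.
\end{condition}

It is standard that \eqref{NS} has a unique solution in $C([0,T],H)\cap L^2([0,T],H^1)$ and defines a strong Markov process. We denote its semigroup by $P_t$.

For a small $\beta>0$, define
\[
\Omega(s)=\cos s-9\beta\cos3s,\qquad h_0(s)=-\Omega''(s)=\cos s-81\beta\cos3s .
\]
The vorticities $\Omega_1=\Omega(x)$ and $\Omega_2=\Omega(y)$ describe a vertical and a horizontal jet. Our steady force is
\begin{equation}\label{force}
h=A\big(h_0(x)+h_0(y)\big)+h_1(x,y),\qquad 0<A\le1,
\end{equation}
where $h_1$ is any $C^1$ function with $\int h_1\,\dif x=\int h_1\,\dif y=0$. One may take $h_1=0$.

\begin{theorem}[A fixed force]\label{T1}
Assume Conditions \ref{C1} and \ref{C2}, and fix $A$ and $h_1$. For every sufficiently small $\beta>0$ there are $\nu_0,C_0>0$ with the following property. If $\nu\le\nu_0$, $i\in\{1,2\}$ and $\|w_0-\frac A\nu\Omega_i\|\le\nu^{-1/2}$, then
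\[
\mP\Big(\big\|\tfrac\nu Aw_t-\Omega_i\big\|\le C_0\sqrt\nu\ \text{ for all }t\le\exp(\nu^{-1/5})\Big)\ge1-\exp(-\nu^{-1/5}).
\]
\end{theorem}

\begin{theorem}[An arbitrary noise]\label{T2}
There is an absolute constant $\theta>0$ with the following property. Let $h_1=0$, $A=\nu^{5\theta/2}$ and $\beta=\nu^{50\theta}$, so that $h\to0$ in $C^\infty$ as $\nu\to0$. Assume only Condition \ref{C1}. If $\nu\le\nu_0(\aleph)$, $i\in\{1,2\}$ and $\|w_0-\frac A\nu\Omega_i\|\le\nu^{-1/2}$, then
\[
\mP\Big(\big\|\tfrac\nu Aw_t-\Omega_i\big\|\le\nu^{1/4}\ \text{ for all }t\le\exp(\nu^{-\theta})\Big)\ge1-\exp(-\nu^{-\theta}).
\]
\end{theorem}

The failure of mixing is detected by a single observable. Let $\bar w$ be the average of $w$ over $x$, and put $\Phi(w)=\|\bar w\|^2/(1+\|w\|^2)$. This function is smooth, takes values in $[0,1]$, has a bounded derivative and does not depend on $\nu$.

\begin{corollary}[Slow mixing]\label{Cor}
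Let $T_\nu=\exp(\nu^{-1/5})$ in the setting of Theorem \ref{T1}, and $T_\nu=\exp(\nu^{-\theta})$ in that of Theorem \ref{T2}. Then
\[
\lim_{\nu\to0}\ \inf_{t\le T_\nu}\Big(P_t\Phi\big(\tfrac A\nu\Omega_2\big)-P_t\Phi\big(\tfrac A\nu\Omega_1\big)\Big)=1 .
\]
In particular, suppose that a probability measure $\mu_\nu$ and constants $C_\nu\ge1$, $\gamma_\nu>0$ satisfy
\begin{equation}\label{mix}
\Big|P_t\Phi(w)-\int\Phi\,\dif\mu_\nu\Big|\le C_\nu e^{-\gamma_\nu t+\|w\|^2},\qquad t\ge0,\ w\in H .
\end{equation}
Then $\gamma_\nu\le(\log(4C_\nu)+\nu^{-2})/T_\nu$ for small $\nu$.
\end{corollary}

Inequality \eqref{mix} is the form in which mixing is obtained in \cite{HM08,DP24}. For our forces it cannot hold with a rate $\gamma_\nu\ge\nu^m$, whatever $m$ is, even if the prefactor is as large as $\exp(\nu^{-m})$. All three statements follow from the next proposition, which is proved in Section \ref{S5}.

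\begin{proposition}[Exit time from a jet]\label{P}
There are absolute constants $c_0,\theta_0\in(0,1/100)$ with the following property. Assume Condition \ref{C1}, and suppose that the parameters and a number $\Lambda$ satisfy
\begin{equation}\label{par}
\Lambda\ge1/c_0,\qquad\beta^{1/4}\Lambda^4\aleph^4\le c_0A^3,\qquad\|h_1\|_{C^1}\le A/\beta,\qquad\nu^{\theta_0}\le\beta .
\end{equation}
If $i\in\{1,2\}$ and $\|w_0-\frac A\nu\Omega_i\|\le\nu^{-1/2}$, then for every $T>0$
\[
\mP\Big(\sup_{t\le T}\big\|\tfrac\nu Aw_t-\Omega_i\big\|>\frac{\Lambda\aleph\sqrt\nu}{A\beta^{3/4}}\Big)\le(1+\nu T)\,\mathsf p,
\qquad\mathsf p=e^{-c_0\Lambda^2}+\exp(-2\nu^{-1/5}).
\]
Under Condition \ref{C2} one can take $\mathsf p=\exp(-2\nu^{-1/5})$. Without noise one can take $\mathsf p=0$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{T1}, \ref{T2} and Corollary \ref{Cor}]
For Theorem \ref{T1}, take $\Lambda=1/c_0$. Then \eqref{par} holds if first $\beta$ and then $\nu$ is small. For Theorem \ref{T2}, take $\theta=\theta_0/50$ and $\Lambda=\nu^{-\theta}$. Then $\beta^{1/4}\Lambda^4A^{-3}=\nu^\theta$, so \eqref{par} holds for small $\nu$, and $\mathsf p\le2\exp(-c_0\nu^{-2\theta})$.

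On the events in the two theorems, $\Phi(w_t)=1-o(1)$ if $i=2$ and $\Phi(w_t)=o(1)$ if $i=1$, uniformly in $t\le T_\nu$. This gives the limit in the corollary. Applying \eqref{mix} to both initial values at $t=T_\nu$ gives $1/2\le2C_\nu\exp(-\gamma_\nu T_\nu+\nu^{-2})$.
\end{proof}

\begin{example}
The set $\cZ_0=\{\pm(1,1),\pm(1,2)\}$ is symmetric, generates $\Z^2$ and contains vectors of different lengths. It therefore satisfies the bracket condition of \cite{HM06,DP24}. It also satisfies Condition \ref{C2}, so Theorem \ref{T1} applies, for instance with $q_k\equiv1$. Theorem \ref{T2} covers every noise considered in \cite{DP24}, as well as smooth noises acting on all modes.
\end{example}

\begin{remark}
Without noise, Proposition \ref{P} shows that for all small $\nu$ the fixed force \eqref{force} keeps an open set of solutions near each of the two jets forever. For $\beta=0$ and $h_1=0$, Marchioro's argument \cite{Ma86} shows instead that one steady state attracts all solutions at every viscosity. Thus on the square torus this uniform global stability is destroyed by arbitrarily small perturbations of the force.
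\end{remark}

\begin{remark}
We do not determine the mixing time for $h=0$, and we do not know whether Condition \ref{C2} can be removed from Theorem \ref{T1}. The exponents have not been optimized. Theorem \ref{T2} shows that a polynomial bound for $h=0$, if true, cannot hold uniformly in any neighbourhood of $h=0$.
\end{remark}

Let us explain the ideas of the proof. The horizontal jet has speed of order $1/\nu$ and is maintained by the part $Ah_0(y)$ of the force. The part $Ah_0(x)$ is equally strong and tries to build the vertical jet, but it is averaged out along the horizontal streamlines. For $\beta=0$ this averaging fails, because $\cos x$ is then a neutral mode of the linearized Euler equation. The third harmonic removes the neutral mode and makes the jet stable in the sense of Arnold \cite{AK98}. That the shape of the vorticity profile decides between jets and vortices on nearly square tori was observed in \cite{BS09}.

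One cannot simply apply the Freidlin--Wentzell theory, since the deterministic dynamics and its basins change with $\nu$. Three difficulties arise.

First, over one viscous time the nonlinear term is much too large to be treated as a perturbation. We use an energy--Casimir functional, for which it cancels exactly.

Second, the transverse force is resonant on the lines where the jet is at rest. To show that it does little work, we prove an inviscid damping estimate for the nonlinear equation. Linear damping near the Kolmogorov flow was developed in \cite{LX19,WZZ20}. We need only an elementary bound for the Rayleigh equation at real wave speeds, because the viscous term supplies one derivative.

Third, the energy and the Casimirs are translation invariant, so they give stability only up to an unknown shift, as in \cite{WZ22,JYZ25}. A shifted jet would be out of phase with the force. We measure the position by a Casimir which has opposite signs on the two flanks of the jet. Transport changes it only when fluid of the wrong vorticity crosses a line on which $\Omega$ is extremal. We bound this flux by the viscous dissipation. For a noise of fixed strength the bound is exactly critical, and a logarithmic loss has to be removed by a commutator estimate at each dyadic scale.

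The paper is organized as follows. In Section \ref{S2} we rescale the equation and construct the Lyapunov function. Section \ref{S3} contains the damping estimate and the bound on the work of the transverse force. Section \ref{S4} controls the drift of the jet, and Section \ref{S5} proves Proposition \ref{P}. The estimate for the Rayleigh equation is proved in the Appendix.

\section{Preliminaries}\label{S2}

\subsection{Notation}

From now on we assume \eqref{par}. Rotation by a right angle preserves the form of the equation and all our hypotheses, and it exchanges the two jets. So we only consider $i=2$, and write $\Omega=\Omega(y)$. A prime on a function of $y$ denotes $\p_y$.

The norm of $H^s$ is $\|w\|_s=\|(-\Delta)^{s/2}w\|$. We write $w_{\neq}=w-\bar w$. A function which does not depend on $x$ is called zonal.

The letters $c,C$ denote positive absolute constants. By \eqref{par}, $\beta\le c_0^4$, and each of $\Lambda,\aleph,1/A$ is at most $1/\beta$. We write
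\[
\e=\sqrt\nu,\qquad X\lesssim Y\quad\text{if}\quad X\le\beta^{-C}Y .
\]
The constant $c_0$ will be chosen small, and $\theta_0$ is chosen last. Since $\beta\ge\e^{2\theta_0}$, we may assume that $\e$ is smaller than any given absolute constant, and that each factor $\beta^{-C}$ below is at most $\e^{-1/100}$.

Let $p=1+2\cos2y$, so that $\sin3y=p\sin y$. The stream function of the jet is $\Psi=G\Omega=\cos y-\beta\cos3y$, and its velocity is $(U,0)$, where
\[
U=\Psi'=-(1-3\beta p)\sin y,\qquad U'=-\Omega,\qquad\Omega'=KU,\qquad K=\frac{1-27\beta p}{1-3\beta p}.
\]
We introduce the symmetric operator
\begin{equation}\label{S}
S=K^{-1}-G=1-G+24\beta p+O(\beta^2).
\end{equation}

\subsection{The rescaled equation}

Put $\tau=\nu t$, $\omega=\frac\nu Aw=\Omega+\rho$ and $\kappa=\e^4/A$. With new standard Brownian motions $W_k$, equation \eqref{NS} becomes
\begin{equation}\label{res}
\dif\omega=\big(\Delta\rho+g-\kappa^{-1}\cK\omega\cdot\nabla\omega\big)\dif\tau+\dif n,\qquad
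n_\tau=\frac\e A\sum_k\int_0^\tau q_ke_k\,\dif W_k .
\end{equation}
Here $g=h_0(x)+h_1/A$ satisfies $\bar g=0$ and $\|g\|_{C^1}\lesssim1$. The velocity of the perturbation is denoted by $u=(u_1,v)=\cK\rho$. Then
\begin{equation}\label{lin}
\cK\omega\cdot\nabla\omega=L\rho+u\cdot\nabla\rho,\qquad L=U\p_x-\Omega'\p_xG=\Omega'\p_xS .
\end{equation}

We decompose $\rho=b\sin y+\eta+\zeta$, where $b\in\R$, $\eta\in\mathrm{span}\{\cos y,\cos x,\sin x\}$, and $\zeta$ contains the modes $|k|>1$. Define
\[
[\rho]^2=\|\zeta\|^2+\beta\|\eta\|^2+\beta^{3/2}b^2,\qquad
\cD(\rho)=\|\zeta\|_1^2+\beta\|\eta\|^2+\beta^{3/2}b^2 .
\]
Thus $\|\rho\|\le\beta^{-3/4}[\rho]$ and $\|\rho\|_1^2\le\beta^{-3/2}\cD(\rho)$.

\subsection{The Lyapunov function}

Fix $T_3\in C_c^\infty(\R)$ with $T_3(\cos y)=\cos3y$. For small $\beta$, the relation
\[
\cC'\big(s-9\beta T_3(s)\big)=s-\beta T_3(s),\qquad s\in\R,
\]
defines a smooth function $\cC$ up to a constant. The function $\cC'(s)-s$ and each of its derivatives are $O(\beta)$. Moreover $\cC'(\Omega)=\Psi$, and hence $\cC''(\Omega)=1/K$. The energy--Casimir functional is
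\[
\cF(\omega)=\int\Big(\cC(\omega)-\frac12\omega G\omega\Big),
\]
where the constant in $\cC$ is chosen so that $\cF(\Omega)=0$.

Next, fix a smooth odd periodic function $\chi(y)$ which equals the sign of $\sin y$ where $|\cos y|\le4/5$. Then $|\Omega|\ge3/4$ on the support of $\chi'$. Let $f$ be a multiple of a fixed smooth, non-decreasing and non-constant function whose derivative is supported in $[-1/2,1/2]$. We normalize it so that $\phi=\chi f'(\Omega)$ satisfies $\la\phi,\sin y\ra=1$. The multiple is bounded uniformly in small $\beta$. The position of the jet and the Lyapunov function are
\[
Y(\omega)=\int\chi(y)f(\omega),\qquad\cV=\cF+\tfrac12\beta^{3/2}Y^2 .
\]
We write $D\cV=\cC'(\omega)-G\omega+\beta^{3/2}Y\chi f'(\omega)$ for the $L^2$ gradient. Since $\bar v=0$, the transport term changes $Y$ at the rate
\begin{equation}\label{I}
I:=-\la\chi f'(\omega),\cK\omega\cdot\nabla\omega\ra=\int\chi'\,v\,\big(f(\omega)-f(\Omega)\big).
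\end{equation}

\begin{lemma}\label{Lyap}
There is an absolute constant $c_1\in(0,1)$ such that the following hold if $\beta$ is small and $\|\rho\|\le\beta$.
\begin{itemize}
\item[(i)] $c_1[\rho]^2\le\cV\le c_1^{-1}[\rho]^2$, \ $|Y|\le C\|\rho\|$ \ and \ $\|D\cV\|\le C[\rho]$.
\item[(ii)] $\la D\cV,\Delta\rho\ra\le-c_1\cD(\rho)$ if $\rho\in H^1$.
\item[(iii)] If $\bar e=0$, then $|\la D\cV,e\ra-\la S\rho_{\neq},e\ra|\le C\|e\|_{L^\infty}\|\rho\|\|\rho_{\neq}\|$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\cC'(\Omega+s)-\cC'(\Omega)=s+\beta\Gamma(y,s)$. The derivatives of $\Gamma$ are bounded uniformly in $\beta$, $\Gamma(y,0)=0$, and $\p_s\Gamma(y,0)=24p+O(\beta)$. With $\rho_1=b\sin y+\eta$ we obtain
\begin{equation}\label{DF}
D\cF=(1-G)\zeta+\beta\Gamma(y,\rho),\qquad\|\Gamma(y,\rho)-24p\rho_1\|\le C(\|\zeta\|+\beta\|\rho\|).
\end{equation}
The functions $p$, $p\cos^2y$, $p\sin^2y$ and $p\sin y\cos y$ have means $1,1,0$ and $0$. Hence
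\[
\|\eta\|^2\le\la p\rho_1,\rho_1\ra\le2\|\eta\|^2 .
\]
Also $1-G\ge1/2$ on the modes $|k|>1$. Integrating \eqref{DF} along the segment from $\Omega$ to $\omega$, we get
\[
\cF=\tfrac12\la(1-G)\zeta,\zeta\ra+12\beta\la p\rho_1,\rho_1\ra+O\big(\beta\|\zeta\|\|\rho\|+\beta^2\|\rho\|^2\big).
\]
The error is $O(\beta^{1/4}[\rho]^2)$. By parity, $Y(\Omega)=0$ and $\la\phi,\eta\ra=0$, so that
\begin{equation}\label{Y}
Y=b+O(\|\zeta\|+\beta\|\rho\|).
\end{equation}
These formulas prove (i).

For (ii), we use $\Delta\rho=\Delta\zeta-\rho_1$ and $\|\nabla\Gamma(y,\rho)\|\le C\|\rho\|_1$ to find
\[
\la D\cF,\Delta\rho\ra\le-\tfrac12\|\zeta\|_1^2-24\beta\|\eta\|^2+C\big(\beta\|\zeta\|_1\|\rho\|_1+\beta^2\|\rho\|^2\big).
\]
Similarly $\|\nabla(\chi f'(\omega)-\phi)\|\le C\|\rho\|_1$, so that $\la\chi f'(\omega),\Delta\rho\ra=-b+O(\|\zeta\|+\|\rho\|_1^2)$. We multiply this by $\beta^{3/2}Y$, and use \eqref{Y} and $|Y|\le C\beta$. The sum of the two contributions is at most
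\[
-\tfrac12\|\zeta\|_1^2-24\beta\|\eta\|^2-\beta^{3/2}b^2+C\beta^{1/4}\cD(\rho).
\]
This proves (ii).

For (iii), write $D\cF=S\rho+r(y,\rho)$, where $|\p_sr(y,s)|\le C|s|$. Since $e$ is orthogonal to zonal functions,
\[
\la D\cV-S\rho_{\neq},e\ra=\la r(y,\rho)-r(y,\bar\rho),e\ra+\beta^{3/2}Y\la\chi(f'(\omega)-f'(\bar\omega)),e\ra .
\]
Both terms satisfy the required bound.
\end{proof}

\subsection{A stopping time and the noise}

Set $\delta=\Lambda\aleph\e/A$, so that $\e\le\delta\lesssim\e$. Put $\tau_*=1+4/c_1^2$. We assume until the last step of Section \ref{S5} that $[\rho_0]\le c_1\delta/2$, and define
\[
\tau_1=\tau_*\wedge\inf\Big\{\tau:\ [\rho_\tau]^2+\int_0^\tau\cD(\rho)\,\dif\tau'\ge\delta^2\Big\}.
\]
Suprema and integrals in $\tau$ are taken over $[0,\tau_1]$ unless stated otherwise. On this interval $\|\rho\|\le\beta$, and
\begin{equation}\label{ap}
\sup\|\zeta\|\le\delta,\quad\int\|\zeta\|_1^2\,\dif\tau\le\delta^2,\quad\sup\|\rho_{\neq}\|\le2\beta^{-1/2}\delta,\quad
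\sup\|\rho\|^2+\int\|\rho\|_1^2\,\dif\tau\lesssim\e^2 .
\end{equation}

We apply It\^o's formula in the variational setting (see \cite{Kr13}) to $\cV$. The transport term does not change $\cF$, and the second derivative of $\cV$ in each direction $e_k$ is bounded by $C$. Therefore Lemma \ref{Lyap} gives
\begin{equation}\label{Ito}
c_1\Big([\rho_{\tau_1}]^2+\int\cD\,\dif\tau\Big)\le\frac{c_1\delta^2}4+\frac{C\delta^2}{\Lambda^2}+M_{\tau_1}
+\int\la D\cV,g\ra\,\dif\tau+\frac{C\beta^{3/4}\delta}\kappa\int|I|\,\dif\tau,
\end{equation}
where $M_\tau=\int_0^{\tau\wedge\tau_1}\la D\cV,\dif n\ra$. We will estimate the last two integrals pathwise on the event
\[
\cE=\Big\{\|n_\tau-n_{j\kappa}\|_3\le\e^{5/2}\ \text{ for all integers }0\le j\le\tau_*/\kappa\text{ and all }\tau\in[j\kappa,(j+1)\kappa]\Big\}.
\]
Let $X$ be a continuous Hilbert-valued martingale starting at $0$, with scalar quadratic variation $\la X\ra$. Then $\cosh(\lambda\|X\|)e^{-\lambda^2\la X\ra/2}$ is a supermartingale, and so
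\begin{equation}\label{exp}
\mP\big(\sup\|X\|\ge r,\ \la X\ra_\infty\le V\big)\le2e^{-r^2/(2V)} .
\end{equation}
In particular
\begin{equation}\label{PE}
\mP(\cE^c)\le2\Big(1+\frac{\tau_*}\kappa\Big)\exp\Big(-\frac{A^3}{2\aleph^2\e}\Big)\le\frac12\exp(-2\nu^{-1/5}).
\end{equation}

Let $\tilde n$ be the piecewise linear interpolation of $n$ at the times $j\kappa$. Put $z=n-\tilde n$ and $\tr=\rho-z$. On $\cE$ we have $\|z\|_3+\kappa\|\p_\tau\tilde n\|_3\le3\e^{5/2}$. Hence $\tr$ also satisfies the last bound in \eqref{ap}. By \eqref{res} and \eqref{lin},
\begin{equation}\label{path}
\kappa\p_\tau\tr+L\tr+u\cdot\nabla\tr=\kappa\Delta\tr+R,\qquad\sup\|R\|_{L^8}\lesssim\e^{5/2},
\end{equation}
where $R=\kappa(g+\p_\tau\tilde n+\Delta z)-Lz-u\cdot\nabla z$.

\section{Inviscid damping and the transverse force}\label{S3}

The aim of this section is to show that $\rho_{\neq}$ is on average much smaller than $\e$, and to deduce that $g$ does little work. For a function $\psi(y)$ and an integer $m\ne0$, let
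\[
|\psi|_m^2=\|\psi'\|^2+m^2\|\psi\|^2,\qquad G_m=(m^2-\p_y^2)^{-1}.
\]

\begin{lemma}\label{Ray}
Let $m\ne0$ be an integer, $\mathsf c\in\R$, and let $\varrho(y)$ be a smooth periodic complex function. Put $\psi=G_m\varrho$ and $r=(U-\mathsf c)\varrho-\Omega'\psi$. Then $|\psi|_m\le C\beta^{-1}|r|_m$.
\end{lemma}

The proof is given in Appendix \ref{App}. Below, $\|\cdot\|_{L^\infty_yL^2_x}$ is the supremum over $y$ of the $L^2$ norm in $x$.

\begin{lemma}\label{Damp}
On $\cE$,
\[
\int\|v\|_{L^\infty_yL^2_x}^2\dif\tau\lesssim\e^{2.99},\qquad
\int\|\rho_{\neq}\|^2\dif\tau\lesssim\e^{2.49},\qquad
\int\|\rho_{\neq}\|_{L^\infty_yL^2_x}^2\dif\tau\lesssim\e^{2.24}.
\]
The last two bounds also hold for $\tr$.
\end{lemma}

\begin{proof}
Let $\rho_m(y)$ be the Fourier coefficients of $\rho$ in $x$, and put $E(\rho)=\sum_{m\ne0}|m|\,|G_m\rho_m|_m^2$. Using $\|\psi\|_{L^\infty}^2\le C|\psi|_m^2/|m|$ and interpolation, we have
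\[
\|v\|_{L^\infty_yL^2_x}^2\le CE(\rho),\qquad\|\rho_{\neq}\|^2\le E(\rho)^{1/2}\|\rho\|_1,\qquad
\|\rho_{\neq}\|_{L^\infty_yL^2_x}^2\le C\|\rho_{\neq}\|\|\rho\|_1 .
\]
In view of \eqref{ap} and the bound on $z$, it suffices to prove that $\int E(\tr)\,\dif\tau\lesssim\e^{2.99}$.

Let $\sigma(\tau)=\min\{1,\e^{-2}\mathrm{dist}(\tau,\R\setminus[0,\tau_1])\}$ and $F=\sigma\tr$. Since $E(\tr)\le\|\tr\|^2$, the times at which $\sigma<1$ contribute $\lesssim\e^4$. So we may replace $\tr$ by $F$. On the whole time axis,
\[
\kappa\p_\tau F+LF=J:=\sigma(R+\kappa\Delta\tr-u\cdot\nabla\tr)+\kappa\dot\sigma\tr .
\]
Let $P$ be the projection on the modes $|k|\le13/\e$. The inequalities of Bernstein and Sobolev give
\[
\|P(u\cdot\nabla\tr)\|\le C\e^{-1/200}\|u\|_{L^{400}}\|\tr\|_1\le C\e^{-1/200}\|\rho\|\|\tr\|_1 .
\]
The other terms of $PJ$ are smaller, and we obtain
\begin{equation}\label{PJ}
\int\|PJ\|^2\,\dif\tau\lesssim\e^{3.99}.
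\end{equation}

Take the Fourier transform in $(\tau,x)$, with dual variables $(\xi,m)$. For $m\ne0$ and $\mathsf c=-\kappa\xi/m$,
\[
(U-\mathsf c)\hat F-\Omega'G_m\hat F=\hat J/(im).
\]
Suppose that $|m|\le1/\e$, and put $N=6(|m|/\e)^{1/2}$, so that $6|m|\le N\le6/\e$. Let $\Pi$ be the Fourier multiplier in $y$ whose symbol is $1$ for $|k_2|\le N$, is $0$ for $|k_2|\ge2N$, and is linear in between. We apply Lemma \ref{Ray} to $\varrho=\Pi\hat F$, for which
\[
r=\Pi\hat J/(im)+[U,\Pi]\hat F-[\Omega',\Pi]G_m\hat F .
\]
The functions $U$ and $\Omega'$ are trigonometric polynomials of degree three. So both commutators have norm $O(1/N)$ on $L^2$, and they only involve frequencies with $N/2\le|k_2|\le3N$. Consequently
\[
|r|_m\le CN|m|^{-1}\|\Pi\hat J\|+CN^{-1}\|\p_y\hat F\| .
\]
Also $|G_m(1-\Pi)\hat F|_m\le N^{-2}\|\p_y\hat F\|$. By the choice of $N$,
\[
|m|\,|G_m\hat F|_m^2\lesssim\e^{-1}\|\Pi\hat J\|^2+\e\,|\hat F|_m^2 .
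\]
For $|m|>1/\e$, the left side is at most $\e^3|\hat F|_m^2$. We sum over $m$ and integrate over $\xi$. Plancherel's identity, \eqref{PJ} and \eqref{ap} complete the proof.
\end{proof}

\begin{lemma}\label{Work}
On $\cE$ we have $\big|\int\la D\cV,g\ra\,\dif\tau\big|\lesssim\e^{2.03}$.
\end{lemma}

\begin{proof}
By Lemma \ref{Lyap}(iii), Lemma \ref{Damp} and the bound on $z$, replacing $D\cV$ by $S\tr$ causes an error $\lesssim\e^{2.24}$. Let $g_1$ be the function with $\p_xg_1=g$ and $\bar g_1=0$. Define
\[
\ell=\e^{0.92},\qquad\varphi=\frac{\Omega'}{\Omega'^2+\ell^2}\,g_1 .
\]
Since $L=\Omega'\p_xS$, testing \eqref{path} with $\varphi$ gives
\begin{equation}\label{corr}
\la g,S\tr\ra=\Big\la\frac{\ell^2g}{\Omega'^2+\ell^2},S\tr_{\neq}\Big\ra+\la\varphi,v\p_y\tr\ra+\la\varphi,u_1\p_x\tr\ra
+\la\varphi,\kappa\p_\tau\tr-\kappa\Delta\tr-R\ra .
\end{equation}
The zeros of $\Omega'$ are simple, so
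\[
\int\frac{\ell^2\,\dif y}{\Omega'^2+\ell^2}\le C\ell,\qquad
\int\frac{|\Omega'|\,\dif y}{\Omega'^2+\ell^2}\le C\log\frac1\ell,\qquad
\|\varphi\|_{L^2_yL^\infty_x}\lesssim\ell^{-1/2},\qquad\|\varphi\|_1\lesssim\ell^{-3/2}.
\]
We integrate \eqref{corr} in time and use Lemma \ref{Damp} and \eqref{ap}.

The first term is $\lesssim\ell\|\tr_{\neq}\|_{L^\infty_yL^2_x}$, and its integral is $\lesssim\ell\e^{1.12}=\e^{2.04}$.

The second term is $\lesssim\ell^{-1/2}\|v\|_{L^\infty_yL^2_x}\|\tr\|_1$, and its integral is $\lesssim\e^{-0.46+1.495+1}=\e^{2.035}$.

In the third term we integrate by parts in $x$. For each $y$,
\[
\Big|\int g_1u_1\p_x\tr\,\dif x\Big|\le C\|\p_x(g_1u_1)\|_{L^\infty_yL^2_x}\|\tr_{\neq}\|_{L^\infty_yL^2_x}
\lesssim\|\rho\|_1\|\tr_{\neq}\|_{L^\infty_yL^2_x}.
\]
So this term contributes $\lesssim\e^{2.12}\log(1/\ell)$.

The last term contributes $\lesssim\kappa\ell^{-1/2}\e+\kappa\ell^{-3/2}\e+\ell^{-1/2}\e^{5/2}\lesssim\e^{2.04}$. The proof is complete.
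\end{proof}

\section{The drift of the jet}\label{S4}

The integrand in \eqref{I} vanishes unless $|\rho|\ge1/4$. The area of this set has time integral $O(\delta^4)$. So we need to bound $v$ there by a multiple of $\delta$. The Sobolev embedding misses this by a logarithm, which would be fatal for Theorem \ref{T1}. We recover the logarithm from the shear, using a bounded Fourier multiplier which is monotone along the shear flow, in the spirit of the multipliers used for the Couette flow in \cite{BVW18}.

\begin{lemma}\label{Drift}
On $\cE$ we have $\int|I|\,\dif\tau\le C\beta^{-1/2}\delta^5$.
\end{lemma}

\begin{proof}
\textbf{Step 1: the area of the misplaced fluid.}
Fix a smooth $\Theta:\R\to[0,1]$ with $\Theta(s)=0$ for $|s|\le1/16$ and $\Theta(s)=1$ for $|s|\ge1/8$. Define
\[
\mu(\tau)=\int\Theta(\tr),\qquad\mu_0(\tau)=\big|\{|\zeta|\ge1/32\}\big| .
\]
We have $\|\tr-\zeta\|_{L^\infty}\le1/32$, so $\{|\tr|\ge1/16\}\subset\{|\zeta|\ge1/32\}$. By the inequalities of Chebyshev and Ladyzhenskaya,
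\begin{equation}\label{mu}
\mu\le\mu_0\le C\delta^2\min\{1,\|\zeta\|_1^2\},\qquad\int\mu_0\,\dif\tau\le C\delta^4 .
\end{equation}
Transport by $(U,0)+u$ does not change $\mu$. Thus \eqref{path} gives
\[
\kappa\dot\mu=\int\Theta'(\tr)\,(\Omega'\p_xG\tr+R)-\kappa\int\Theta''(\tr)|\nabla\tr|^2 .
\]
Since $\|\Omega'\p_xG\tr+R\|_{L^8}\lesssim\e$, the first term is $\lesssim\e\mu_0^{7/8}$ in absolute value. Therefore
\begin{equation}\label{dmu}
\kappa\sup\mu+\int\kappa|\dot\mu|\,\dif\tau\lesssim\e^{9/2}.
\end{equation}

\textbf{Step 2: dyadic decomposition.}
Write $I=\la\Omega v,\Xi\ra$, where $\Xi=\chi'\Omega^{-1}(f(\omega)-f(\Omega))$. Then $|\Xi|\le C\Theta(\tr)$, and so $\|\Xi\|_{L^1}+\|\Xi\|^2\le C\mu$. Moreover
\[
\Omega v=-\p_xG(\Omega\tr)+v_0,\qquad v_0=[\p_xG,\Omega]\rho_{\neq}-\p_xG(\Omega z).
\]
The commutator maps $L^2$ into $H^2$, so $\|v_0\|_{L^\infty}\le C\beta^{-1/2}\delta$ by \eqref{ap}. By \eqref{mu}, the contribution of $v_0$ is at most $C\beta^{-1/2}\delta^5$.

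For $N=1,2,4,\dots$, let $\Pi_N$ be the projection on the modes $N\le|k|<2N$, and put
\[
s_N=N^{-1}\|\Pi_N\p_x(\Omega\tr)\| .
\]
Then $\|\Pi_N\p_xG(\Omega\tr)\|_{L^\infty}\le Cs_N$. We always have $s_N\le C\beta^{-1/2}\delta$. For $N\ge8$ the first Fourier shell of $\rho$ does not contribute to $\Pi_N(\Omega\tr)$, and so $s_N\le C\delta$.

The sum of the pieces $\Pi_N\p_xG(\Omega\tr)$ with $N\ge1/\delta$ has $L^2$ norm at most $C\delta^2(\|\zeta\|_1+\delta)$. Since $\|\Xi\|\le C\delta\|\zeta\|_1$, it contributes at most $C\delta^5$. We conclude that
\begin{equation}\label{sum}
\int|I|\,\dif\tau\le C\beta^{-1/2}\delta^5+C\sum_{8\le N<1/\delta}\int\mu s_N\,\dif\tau,
\end{equation}
and that each term of the sum is at most $C\delta^5$.

\textbf{Step 3: a commutator estimate.}
Let $N\le1/\e$ and $\lambda=N^{-1}+N\e$. Then $\e^{1/2}\le\lambda\le2$. We claim that
\begin{equation}\label{claim}
\int\mu s_N\,\dif\tau\lesssim\delta^5\lambda^{1/6}.
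\end{equation}
Put $B=(2/\lambda)^{1/3}\ge1$. Choose a smooth odd function $\alpha$, supported in $[-4B,4B]$, such that $\alpha'=1$ on $[-2,2]$, $\alpha'\ge-C/B$ everywhere, and $|\alpha|+|\alpha'|+|\alpha''|\le C$. Fix a smooth even $\alpha_0\ge0$, equal to $1$ on $[-2,2]$ and supported in $[-4,4]$. Let $\mathsf a$ and $\mathsf b$ be the Fourier multipliers with the real even symbols
\[
a(k)=\alpha_0\Big(\frac{k_1}N\Big)\frac{k_1}N\,\alpha\Big(\frac{k_2}N\Big),\qquad
k_1\p_{k_2}a(k)=\alpha_0\Big(\frac{k_1}N\Big)\frac{k_1^2}{N^2}\,\alpha'\Big(\frac{k_2}N\Big).
\]
Set $Q=\la\mathsf a\tr,\Omega\tr\ra$, so that $|Q|\lesssim\e^2$. We compute the contribution of each term of \eqref{path} to $\kappa\dot Q$.

The term $U\p_x\tr$ contributes $\la[U,\mathsf a]\p_x\tr,\Omega\tr\ra$. Multiplication by $e^{ijy}$ shifts $k_2$ by $j$, and $U$ has degree three. Since $|k_1\p_{k_2}^2a|\le C/N$, Taylor's formula gives, in operator norm,
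\[
[U,\mathsf a]\p_x=-U'\mathsf b+O(1/N)=\mathsf b\,\Omega+O(1/N).
\]
Hence this contribution is
\[
\la\mathsf b\,\Omega\tr,\Omega\tr\ra+O(N^{-1}\|\tr\|^2)\ge s_N^2-C(B^{-1}+N^{-1})\|\tr\|^2 .
\]

The term $\Omega'\p_xG\tr$ contributes $O(N^{-1}\|\tr\|^2)$, because $|a(k)|\le C|k_1|/N$ and $\p_x^2G$ is bounded.

The term $u\cdot\nabla\tr$ contributes
\[
\la[u\cdot\nabla,\mathsf a]\tr,\Omega\tr\ra+\la v\Omega'\mathsf a\tr,\tr\ra .
\]
In the Fourier basis, the entries of the commutator have modulus $|\hat u_{k-l}\cdot l|\,|a(l)-a(k)|$. They vanish unless $k$ or $l$ lies in the support of $a$, and $\hat u_{k-l}\cdot l=\hat u_{k-l}\cdot k$. As $|\nabla a|\le C/N$, they are bounded by $CB|k-l||\hat u_{k-l}|$. The support of $a$ contains at most $CBN^2$ lattice points. So the Hilbert--Schmidt norm of the commutator is at most $CB^{3/2}N\|\rho\|$. Also $\|\mathsf a\tr\|_{L^\infty}\le CB^{1/2}N\|\tr\|$. Thus this contribution is $\lesssim B^{3/2}N\e^3\lesssim\lambda^{1/2}\e^2$ in absolute value.

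Finally, the terms $\kappa\Delta\tr$ and $R$ contribute $\lesssim\kappa B^2N^2\e^2+\e^{7/2}\lesssim\lambda\e^2$ in absolute value.

Altogether $s_N^2\le\kappa\dot Q+\beta^{-C}\e^2\lambda^{1/3}$. We multiply by $\mu$ and integrate by parts in time. By \eqref{mu} and \eqref{dmu},
\[
\int\mu s_N^2\,\dif\tau\lesssim\e^{13/2}+\e^6\lambda^{1/3}\lesssim\e^6\lambda^{1/3}.
\]
The Cauchy--Schwarz inequality and \eqref{mu} now give \eqref{claim}.

\textbf{Step 4: summation.}
By \eqref{claim}, there is an absolute constant $C_1$ such that the terms of \eqref{sum} with $\beta^{-C_1}\le N\le\beta^{C_1}/\e$ have sum at most $C\delta^5$. There are $O(\log(1/\beta))$ other terms, and each is at most $C\delta^5$. Since $\log(1/\beta)\le C\beta^{-1/2}$, the proof is complete.
\end{proof}

\section{Proof of Proposition \ref{P}}\label{S5}

\subsection{The control of the martingale}

Let $\cE_1=\cE\cap\{M_{\tau_1}\le c_1\delta^2/4\}$. We show that $\mP(\cE_1^c)\le\mathsf p$. This is clear if there is no noise.

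In general, Lemma \ref{Lyap}(i) and the definition of $\tau_1$ give
\[
\la M\ra_\infty\le\frac{C\aleph^2\e^2}{A^2}\int[\rho]^2\,\dif\tau\le\frac{C\delta^4}{\Lambda^2}.
\]
By \eqref{exp}, $\mP(M_{\tau_1}>c_1\delta^2/4)\le2e^{-c\Lambda^2}\le e^{-c_0\Lambda^2}$ if $c_0$ is small. Together with \eqref{PE}, this is the required bound.

Under Condition \ref{C2}, $\bar e_k=0$ for all $k\in\cZ_0$. So Lemma \ref{Lyap}(iii) gives $|\la D\cV,e_k\ra|\le C\|\rho_{\neq}\|$. By Lemma \ref{Damp}, $\la M\ra_\infty\lesssim\e^{4.49}$ on $\cE$. Then \eqref{exp} yields
\[
\mP\big(\cE\cap\{M_{\tau_1}>c_1\delta^2/4\}\big)\le2\exp(-\e^{-0.48})\le\tfrac12\exp(-2\nu^{-1/5}),
\]
and we conclude again by \eqref{PE}.

\subsection{One viscous time}

On $\cE_1$ we insert Lemmas \ref{Work} and \ref{Drift} into \eqref{Ito}. Since $\delta\ge\e$ and $\delta^4/\kappa=\Lambda^4\aleph^4A^{-3}$, we obtain
\[
[\rho_{\tau_1}]^2+\int_0^{\tau_1}\cD\,\dif\tau\le\delta^2\Big(\frac12+\frac C{\Lambda^2}+C\e^{0.02}+C\beta^{1/4}\Lambda^4\aleph^4A^{-3}\Big).
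\]
By \eqref{par}, the right side is at most $\frac34\delta^2$ if $c_0$ and $\theta_0$ are small. Hence $\tau_1=\tau_*$ on $\cE_1$. In particular
\[
\sup_{\tau\le\tau_*}\|\rho_\tau\|\le\beta^{-3/4}\delta,\qquad\int_1^{\tau_*}[\rho]^2\,\dif\tau\le\delta^2 .
\]
Since $\tau_*-1=4/c_1^2$, the stopping time $\inf\{\tau\ge1:[\rho_\tau]\le c_1\delta/2\}$ is at most $\tau_*$ on $\cE_1$.

\subsection{Iteration}

We have proved the following. Starting from $[\rho_0]\le c_1\delta/2$, with probability at least $1-\mathsf p$ the process returns to this set at a stopping time $\tau\ge1$, and satisfies $\|\rho\|\le\beta^{-3/4}\delta$ until then.

The initial values in Proposition \ref{P} satisfy $[\rho_0]\le\|\rho_0\|\le\e/A\le c_0\delta\le c_1\delta/2$. The interval $0\le t\le T$ corresponds to $0\le\tau\le\nu T$, and it is covered by at most $1+\nu T$ such cycles. By the strong Markov property,
\[
\mP\Big(\sup_{\tau\le\nu T}\|\rho_\tau\|>\beta^{-3/4}\delta\Big)\le(1+\nu T)\,\mathsf p .
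\]
Since $\rho=\frac\nu Aw-\Omega$ and $\delta=\Lambda\aleph\sqrt\nu/A$, the proof is complete. \qed

\appendix
\section{Proof of Lemma \ref{Ray}}\label{App}

Recall that $\varrho=m^2\psi-\psi''$ and $\Omega'=-U''=KU$. In this appendix $S\varrho=\varrho/K-\psi$. The definition of $r$ can be written in the three forms
\begin{equation}\label{three}
(U-\mathsf c)\varrho=r-U''\psi,\qquad(U-\mathsf c)S\varrho=r/K+\mathsf c\psi,\qquad\Omega'S\varrho=r+\mathsf c\varrho .
\end{equation}
A star denotes complex conjugation.

\textbf{Step 1: small wave speeds.}
We have $1-G_m\ge1/2$, except on the constants when $|m|=1$, and $p$ has mean $1$. So \eqref{S} implies $\int(S\varrho)\varrho^*\ge c\beta\|\varrho\|^2$ for small $\beta$.

If $|\mathsf c|\le1/2$, then $U-\mathsf c$ has two zeros, at which $|U'|\ge1/2$. Hardy's inequality and the second identity in \eqref{three} give
\[
c\beta\|\varrho\|\le\|S\varrho\|\le C|(U-\mathsf c)S\varrho|_m\le C|r|_m+C|\mathsf c|\,\|\varrho\| .
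\]
Since $|\psi|_m\le\|\varrho\|$, this proves the lemma for $|\mathsf c|\le c_2\beta$, where $c_2$ is a small absolute constant.

\textbf{Step 2: a bound for $\psi'$.}
We show that, for every real $\mathsf c$,
\begin{equation}\label{poh}
|\psi|_m^2\le C\big(m^2\|\psi\|^2+|r|_m^2\big).
\end{equation}
For $F=(U-\mathsf c)\varrho$, an integration by parts gives
\[
\mathrm{Re}\int(2U'F'+U''F)\varrho^*=\|U'\varrho\|^2 .
\]
On the left we substitute $F=r-U''\psi$. The contribution of $r$ is at most $C|r|_m(\|U'\varrho\|+|\psi|_m)$. After integration by parts, the contribution of $-U''\psi$ is
\[
\mathrm{Re}\int\big(2U'U''\psi'+(2U'U'''+U''^2)\psi\big)(\psi''-m^2\psi)^*
=-\int(2U''^2+3U'U''')|\psi'|^2+O(m^2\|\psi\|^2).
\]
Since $U'^2+U''^2\ge1/2$, we obtain
\[
\|U'\varrho\|^2+\|\psi'\|^2\le C\|U'\psi'\|\|\psi'\|+Cm^2\|\psi\|^2+C|r|_m\big(\|U'\varrho\|+|\psi|_m\big).
\]
Testing $\varrho=m^2\psi-\psi''$ with $U'^2\psi^*$ gives $\|U'\psi'\|^2\le C\|U'\varrho\|\|\psi\|+C\|\psi\|^2$. Now \eqref{poh} follows from Young's inequality.

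\textbf{Step 3: the other wave speeds.}
Let $|\mathsf c|\ge c_2\beta$. We use the displacement variable of Howard \cite{Ho61}, which here is smooth across the critical layers. Put $\xi=S\varrho/\mathsf c$ and $\psi_1=(U-\mathsf c)\xi$. By \eqref{three},
\[
\psi_1=\psi+\frac r{\mathsf cK},\qquad
(m^2-\p_y^2)\psi_1+U''\xi=\frac1{\mathsf c}\Big((m^2-\p_y^2)\frac rK-r\Big).
\]
We multiply the second equation by $\psi_1^*$ and integrate. This gives
\[
\int(U-\mathsf c)^2\big(|\xi'|^2+m^2|\xi|^2\big)\le C|\mathsf c|^{-1}|r|_m|\psi_1|_m .
\]
The left side is at least $m^2\|\psi_1\|^2$. Therefore
\[
m^2\|\psi\|^2\le C|\mathsf c|^{-1}|r|_m|\psi|_m+C|\mathsf c|^{-2}|r|_m^2 .
\]
Combining this with \eqref{poh}, we get $|\psi|_m\le C(1+|\mathsf c|^{-1})|r|_m\le C\beta^{-1}|r|_m$. The proof is complete. \qed

\end{document}
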